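\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\nn}[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Critical Ising models on spread-out Erd\H{o}s--R\'enyi graphs]{Fluctuations of the magnetization for critical Ising models on spread-out Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising model on the random graph in which any two points of $\Z^d$, $d\ge5$, at distance at most $L$ are joined with probability $p$. If $p^2L^d$ is large, then for almost every graph the critical spin field converges to the Gaussian free field, and the near-critical field converges to the massive free field. The normalization does not depend on the realization of the graph.
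\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Description of the model}
We consider ferromagnets from which bonds have been removed at random. The mean-field version, the Ising model on an Erd\H{o}s--R\'enyi graph, was introduced by Bovier and Gayrard \cite{BG}. We keep their Hamiltonian but give the graph a finite dimension.

Fix $d\ge5$, $L\in\N$ and $p\in(0,1]$. Let $|x|$ be the maximum norm, $\Lambda_r=\{x\in\Z^d:|x|\le r\}$ and $N=|\Lambda_L|-1$. Every pair $\{x,y\}$ with $0<|x-y|\le L$ belongs to the random edge set $\Gamma$ with probability $p$, independently. We write $\P$, $\E$ and $\|\cdot\|_q$ for the law of $\Gamma$, its expectation and its $L^q$-norm. The Hamiltonian is
\[
H(\sigma)=-\frac1{Np}\sum_{\{x,y\}\in\Gamma}\sigma_x\sigma_y,\qquad\sigma\in\{-1,+1\}^{\Z^d}.
\]
Let $\langle\cdot\rangle_\beta$ be the infinite-volume Gibbs state with free boundary conditions. It depends on $\Gamma$. With $J(x)=N^{-1}\one\{0<|x|\le L\}$, put
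\begin{gather*}
G_\beta(x,y)=\langle\sigma_x\sigma_y\rangle_\beta,\qquad\tau_\beta(x)=\E G_\beta(0,x),\\
\chi(\beta)=\sum_x\tau_\beta(x),\qquad\xi(\beta)^2=\frac1{2d\,\chi(\beta)}\sum_x|x|_2^2\,(J*\tau_\beta)(x).
\end{gather*}
The susceptibility $\chi$ is the variance per site of the total spin, and $\xi$ is the correlation length. The critical point is $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$.

On random graphs without geometry the fluctuations of the magnetization are well understood. For the Erd\H{o}s--R\'enyi graph on $N$ vertices, Kabluchko, L\"owe and Schubert \cite{KLS1} proved a quenched Central Limit Theorem when $\beta<1$ and $p^3N^2\to\infty$. They treated smaller $p$ and $\beta=1$ in \cite{KLS2}. Other graphs are studied in \cite{DM,GGHP}, and Prodromidis and Sly \cite{PS} found the critical law on sparse random graphs.

Behind these results lies an older question \cite{F86}: does dilution change the critical fluctuations of a ferromagnet in finite dimension? For $d>4$ the Harris criterion \cite{H} predicts that it does not, so the scaling limit should be the Gaussian free field. For $p=1$ and large $L$ this follows from the Gaussianity theorems of Aizenman \cite{A} and Fr\"ohlich \cite{F82} together with Sakai's lace expansion \cite{S}. For fixed $p<1$ and large $L$, however, the critical system contains arbitrarily large regions that are locally ordered \cite{Gr}. No expansion parameter is then uniformly small, and there is no reflection positivity.

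Rigorous work on dilute lattice models includes the phase boundary \cite{ACCN}, lower bounds on a finite-size correlation length \cite{CCFS} and smoothness in the Griffiths phase \cite{DKP}. In the plane, the preprint \cite{O} obtains $\mathrm{SLE}_3$ interfaces for weak bond disorder. We know of no published scaling limit for the critical spin field with independent dilution in any dimension $d\ge3$. Our aim is to prove one.

\subsection{Main results}
All three theorems assume that
\begin{equation}\label{ass}
d\ge5\qquad\text{and}\qquad Np^2\ge C_0,
\end{equation}
where $C_0$ is a sufficiently large constant depending only on $d$. This covers every $p\in(0,1]$ once $L$ is large. The parameters $L$ and $p$ stay fixed in all limits.

We will see that $\xi$ increases continuously and strictly to $\xi(\beta_c):=\infty$. For large $n$, let $s_n$ be the value of $\chi(\beta)$ at the point where $\xi(\beta)=n$. A \emph{test function} is a bounded, compactly supported, Riemann integrable $f:\R^d\to\R$. The rescaled spin field is
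\[
\Phi_n(f)=\frac1{\sqrt{n^ds_n}}\sum_{x\in\Z^d}f(x/n)\,\sigma_x .
\]

\begin{theorem}\label{thm:main}
Let $\beta_n\le\beta_c$ satisfy $n/\xi(\beta_n)\to m\in[0,\infty)$, and let $f_1,\dots,f_r$ be test functions. For $\P$-almost every $\Gamma$, the law of $(\Phi_n(f_i))_{i\le r}$ under $\langle\cdot\rangle_{\beta_n}$ converges to the centered Gaussian law with covariances
\[
\int_{\R^d}f_i\,(m^2-\Delta)^{-1}f_j\;dx .
\]
In particular, at $\beta_c$ the quenched scaling limit is the Gaussian free field.
\end{theorem}

The indicator of a cube gives an almost sure Central Limit Theorem for the magnetization at the critical point. The covariance is identified by the next result. Write $\hat\tau_\beta(k)=\sum_x\tau_\beta(x)e^{ik\cdot x}$ and $\pi_\beta=\hat\tau_\beta/\chi(\beta)$. Since $\tau_\beta$ is positive definite, $0\le\pi_\beta\le1$.

\begin{theorem}\label{thm:two}
\begin{enumerate}
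\item[(a)] As $\beta\uparrow\beta_c$, locally uniformly in $\kappa\in\R^d$,
\[
\pi_\beta(\kappa/\xi(\beta))\to\frac1{1+|\kappa|_2^2}.
\]
Moreover, $\chi$ is a regularly varying function of $\xi$ with index $2$. Thus $s_n=n^{2+o(1)}$, and $\xi(\beta)=(\beta_c-\beta)^{-1/2+o(1)}$.
\item[(b)] As $\beta\uparrow\beta_c$, $\chi(\beta)^{-1}\sum_zG_\beta(0,z)$ converges in every $L^q$, $q<\infty$, to a random variable $\psi$. Almost surely, $\psi>0$ if and only if $0$ lies in an infinite component of $\Gamma$.
\end{enumerate}
\end{theorem}

So the disorder survives in a local amplitude $\psi$, while the exponents keep their mean-field values. The ordered regions are controlled by the following bounds. Put
\[
\nn x=\max(1,|x|/L),\qquad\alpha=d-2-\tfrac1{10},\qquad h(x)=\delta_0(x)+(Np)^{-1}\nn x^{-\alpha}.
\]
We use matrix notation, so that $G_\beta f(x)=\sum_zG_\beta(x,z)f(z)$.

\begin{theorem}\label{thm:mom}
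We have $1\le\beta_c\le2$, $\chi(\beta_c)=\infty$, and for $\beta'\le\beta<\beta_c$
\begin{equation}\label{chi}
0.99\,\chi^2\le\partial_\beta\chi\le\chi^2,\qquad\frac{\xi(\beta')^2}{\xi(\beta)^2}\le\Big(\frac{\chi(\beta')}{\chi(\beta)}\Big)^{0.98}.
\end{equation}
For all $q\in\N$, $\beta\le\beta_c$, $x\in\Z^d$ and $f:\Z^d\to[0,\infty)$,
\begin{equation}\label{mom}
\|G_\beta(0,x)\|_q\le C_q\,h(x),\qquad\|G_\beta f(x)\|_q\le C_q\sup(\tau_\beta*f).
\end{equation}
\end{theorem}

\begin{remark}
Several ingredients are borrowed. Differential inequalities for $\tau_\beta$ are turned into decay estimates by a theorem of Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Weighted counts of the sites on a current cluster were used to prove mixing by Aizenman and Duminil-Copin \cite{ADC}. Panis \cite{P} applied that mixing to the derivative of the pure susceptibility. Our hierarchy of bad regions is a multiscale analysis in the tradition of \cite{FS}. The main new steps are Proposition~\ref{prop:mom}, which deduces all moments of $G_\beta$ from the first, and Proposition~\ref{prop:hom}, which proves mixing in a random environment.
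\end{remark}

Section~2 collects correlation inequalities. Section~3 proves Theorem~\ref{thm:mom}. Section~4 derives an asymptotic differential equation for $\pi_\beta$, and Section~5 deduces Theorems~\ref{thm:main} and~\ref{thm:two}.

\section{Technical preparation}

Put $\theta=\tanh(\beta/(Np))$, so that $p\theta\le\beta/N$. We often omit the index $\beta$. For an edge set $E$, let $G_E$ be the two-point function on $E$. It increases with $E$ by Griffiths' inequality. For a vertex set $D$, let $G_E^D$ be the two-point function after deleting $D$, with value $0$ if an argument lies in $D$. Let $G^D=G^D_\Gamma$. Inequalities are proved on finite graphs and extend to $\Z^d$ by exhaustion. We use the Lebowitz and tree diagram bounds \cite{A} on the fourth cumulant $U_4$ of the spins:
\begin{equation}\label{tree}
0\le-U_4(x_1,\dots,x_4)\le2\sum_u\prod_{i=1}^4G(x_i,u).
\end{equation}

\subsection{Backbones}
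Fix an order of the edges. For a path $\gamma=(v_0,\dots,v_n)$, let $\bar\gamma$ consist of the edges $v_{i-1}v_i$ and, for each $i$, all edges at $v_{i-1}$ that precede $v_{i-1}v_i$. If some step of $\gamma$ uses an edge of $\bar\gamma'$, where $\gamma'$ is the part of $\gamma$ before that step, put $\rho_E(\gamma)=0$. Otherwise put
\[
\rho_E(\gamma)=\one\{\gamma\subset E\}\,\theta^n\,\frac{Z(E\setminus\bar\gamma)}{Z(E)},\qquad Z(E)=\sum_{F\subset E\text{ with even degrees}}\theta^{|F|}.
\]
We write $\gamma:x\to y$ if $\gamma$ starts at $x$ and ends at its first visit to $y$. The following facts are standard \cite{A,PV}.
\begin{enumerate}
\item[(B1)] $G_E(x,y)=\sum_{\gamma:x\to y}\rho_E(\gamma)$.
\item[(B2)] $\rho_E(\gamma\circ\gamma')=\rho_E(\gamma)\,\rho_{E\setminus\bar\gamma}(\gamma')$.
\item[(B3)] $Z(E\setminus\bar\gamma)/Z(E)$ is decreasing in $E$ and in $\beta$.
\end{enumerate}
We write $\gamma:x\to(w,w')$ if $\gamma$ starts at $x$ and its last step goes from $w$ to $w'$.

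\begin{lemma}\label{lem:back}
Let $e=\{w,w'\}$ be an edge and $D$ a vertex set.
\begin{enumerate}
\item[(a)] $\sum_{\gamma:x\to(w,w')}\rho_E(\gamma)\le\one\{e\in E\}\,\theta\,G_{E\setminus e}(x,w)$.
\item[(b)] $G_{E\cup e}(s,t)\le G_E(s,t)+\theta G_E(s,w)G_E(w',t)+\theta G_E(s,w')G_E(w,t)$.
\item[(c)] $G_E(s,t)-G_E^D(s,t)\le\sum_{u\in D}G_E(s,u)G_E(u,t)$.
\item[(d)] If $s\in D$ and $t\notin D$, then $G_E(s,t)\le\theta\sum_{y\in D,\,y'\notin D}\one\{yy'\in E\}\,G_E^D(y',t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), detach $e$ from $w'$ and let it end in a new vertex $w^*$. This leaves $Z(E\setminus\bar\gamma)$ unchanged and lowers $Z(E)$ to $Z(E\setminus e)$. So the sum is at most the correlation of $x$ and $w^*$, which is $\theta G_{E\setminus e}(x,w)$.

In (b) and (c), the paths avoiding $e$, respectively $D$, are handled by (B3). The other paths are cut after $e$, respectively at their first visit to $D$, and we use (B2) and (a). For (d), cut the path from $t$ when it first enters $D$ and bound the remaining correlation by $1$. Then delete the other edges at $D$ using (B3), and apply (a).
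\end{proof}

A \emph{weight on} a finite edge set $B$ is a random variable $X=\one\{B\subset\Gamma\}X'$ with $X'\ge0$ decreasing in $\Gamma$. The FKG inequality for the edges outside $B$ gives
\begin{equation}\label{fkg}
\E[XF]\le\E X\cdot\E F(\Gamma\cup B)\qquad\text{for all increasing }F\ge0.
\end{equation}
By (B3), $\rho_\Gamma(\gamma)$ is a weight on $\gamma$. By Lemma~\ref{lem:back}(a),
\begin{equation}\label{prefix}
\sum_{\gamma:x\to(w,w')}\E\rho_\Gamma(\gamma)\le p\theta\,\tau(w-x)\le\beta\,\tau(w-x)J(w'-w).
\end{equation}

\begin{lemma}\label{lem:weight}
Let $X$ be a weight on $B$, let $R\supset B$ be a fixed edge set, and let $V:\Z^d\to[0,\infty)$. Then $X\rho_{\Gamma\setminus R}(\gamma)$ is a weight on $B\cup\gamma$, and
\[
\sum_{\gamma:u\to v}\E[X\rho_{\Gamma\setminus R}(\gamma)]\prod_{w\in\gamma}(1+V(w))\le\E X\sum_{n\ge0}\big(\tau(V\tau)^n\big)(u,v).
\]
The product is over distinct vertices, $V$ is read as a diagonal matrix, and $\tau(u,v)=\tau(v-u)$.
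\end{lemma}

\begin{proof}
The first claim is (B3). For $V=0$ use (B1) and \eqref{fkg}, noting that $G_{\Gamma\setminus R}$ does not depend on the edges in $B$. In general, expand the product and cut $\gamma$ at the first visits to the selected vertices. By (B2) the pieces can be summed one at a time, from the last to the first, using the case $V=0$.
\end{proof}

\begin{lemma}\label{lem:amp}
Let $F$ and $F_e$ be nonnegative and increasing, with $F(E\cup e)-F(E)\le F_e(E)$ for all $e\notin E$. Then
\[
\E[G(z,v)F]\le\tau(v-z)\,\E F+\beta\sum_{w,w'}\tau(w-z)J(w'-w)\,\E[G(w',v)F_{ww'}].
\]
\end{lemma}

\begin{proof}
Use (B1), and remove the edges of $\gamma$ one by one from the argument of $F$. With (B2) this bounds $G(z,v)F$ by
\[
\sum_{\gamma:z\to v}\rho_\Gamma(\gamma)F(\Gamma\setminus\gamma)+\sum_{w,w'}\;\sum_{\gamma:z\to(w,w')}\rho_\Gamma(\gamma)\,G_{\Gamma\setminus\bar\gamma}(w',v)\,F_{ww'}(\Gamma\setminus\gamma).
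\]
Now apply \eqref{fkg}, monotonicity and \eqref{prefix}.
\end{proof}

\subsection{Random currents}
The next lemma holds for a fixed graph. Write $T_{xy}(s,z)$ for the Gibbs covariance of $\sigma_s\sigma_z$ and $\sigma_x\sigma_y$.

\begin{lemma}\label{lem:cur}
Let $\beta\le2$.
\begin{enumerate}
\item[(a)] Let $\omega\ge0$ be a summable function of the vertices, read as a diagonal matrix, and let $W=G-2G\omega G+2G\omega G\omega G$. Then $W$ has nonnegative entries, and for finite $D$
\[
\big|(G^D-G^D\omega G^D)(y,z)\big|\le C_D\sqrt{G(y,z)W(y,z)},
\]
where $C_D$ depends only on $|D|$ and $p$.
\item[(b)] If $|f|\le1$, $|f'|\le2$ and $G1$ is finite, then for every $r$
\begin{align*}
\Big|\sum_{s,z}f(s)f'(z)T_{xy}(s,z)\Big|\le{}&G1(x)\max_{D\subset\Lambda_r}|G^Df'(y)|+G1(y)\max_{D\subset\Lambda_r}|G^Df'(x)|\\
&+4\sum_{u\notin\Lambda_r}G1(u)^2\,G(x,u)G(y,u).
\end{align*}
\end{enumerate}
\end{lemma}

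\begin{proof}
Let $\mathbf P_{yz}$ be the law of two independent random currents with sources $\{y\}\triangle\{z\}$ and $\emptyset$. Let $\mathcal C$ be the cluster of $y$ in their sum. Terms with $G(y,z)=0$ are read as $0$. The switching lemma \cite{A} gives
\begin{equation}\label{sw}
G(y,z)\,\mathbf P_{yz}[u\in\mathcal C]=G(y,u)G(u,z).
\end{equation}
By \cite[Proposition A.3]{ADC}, whose proof applies to any finite graph,
\[
G(y,z)\,\mathbf P_{yz}[u,v\in\mathcal C]\le G(y,u)G(u,v)G(v,z)+G(y,v)G(v,u)G(u,z).
\]

(a) These two facts give $G(y,z)\,\mathbf E_{yz}(1-\omega(\mathcal C))^2\le W(y,z)$, where $\omega(\mathcal C)=\sum_{u\in\mathcal C}\omega(u)$. We may assume $y\notin D$. Let $A$ be the event that both currents vanish on all edges touching $D$. A single sourceless current does so with some probability $c_D\ge e^{-2|D|/p}$. Applying \eqref{sw} to the graph without $D$ gives
\[
G(y,z)\,\mathbf E_{yz}\big[\one_A(1-\omega(\mathcal C))\big]=c_D^2\,(G^D-G^D\omega G^D)(y,z).
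\]
Now use the Cauchy--Schwarz inequality.

(b) By switching, $T_{xy}(s,z)$ is the normalized weight of the pairs of currents with sources $\{s\}\triangle\{z\}\triangle\{x\}\triangle\{y\}$ and $\emptyset$ in which $s$ and $z$ are not connected. The cluster of $s$ then contains exactly one of $x,y$. Conditioning on it gives
\[
T_{xy}(s,z)=G(s,x)\,\mathbf E_{sx}G^{\mathcal C}(y,z)+G(s,y)\,\mathbf E_{sy}G^{\mathcal C}(x,z).
\]
Replace $\mathcal C$ by $\mathcal C\cap\Lambda_r$. By Lemma~\ref{lem:back}(c) and \eqref{sw}, each term changes by at most $\sum_{u\notin\Lambda_r}G(s,u)G(x,u)G(y,u)G(z,u)$. Sum over $z$ and then over $s$.
\end{proof}

\subsection{Decay from differential inequalities}
We quote the following from \cite[Section 1.2]{DMPS}, specialized to our $J$ and to the exponent
\[
a=d-2-\tfrac1{20}.
\]

\begin{theorem}[\cite{DMPS}]\label{thm:box}
Let $(\tau_\beta)$ be nonnegative lattice-symmetric functions with $\tau_0=\delta_0$. Suppose they are nondecreasing and differentiable in $\beta\in[0,\beta_c)$, decay exponentially for each such $\beta$, and are left-continuous at $\beta_c$ if $\beta_c<\infty$. Suppose that for $\beta'\le\beta<\beta_c$
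\begin{align}
\tau_\beta&\le\tau_{\beta'}+(\beta-\beta')\,\tau_{\beta'}*J*\tau_\beta,\label{I1}\\
\partial_\beta\tau_\beta&\ge\tau_\beta*(J-H_\beta)*\tau_\beta,\label{I2}
\end{align}
where $H_\beta\ge0$ is even, decays exponentially, is continuous in $\beta$, and $H_0=0$. Then
\[
\mathcal E(\beta)=\sup_{t\le\beta}\sum_x\Big(1+\frac{|x|_2^2}{2d\,\xi(t)^2}\Big)H_t(x)
\]
is continuous. There are $c,C_1>0$ and $\delta\in(0,1/100]$, depending only on $d$, such that $\mathcal E(\beta)<\delta$ implies $\beta\le2$, the bounds \eqref{chi}, and
\begin{equation}\label{decay}
\tau_\beta(x)\le\delta_0(x)+C_1N^{-1}\nn x^{-a}e^{-c|x|/\xi(\beta)}.
\end{equation}
\end{theorem}

\section{Expectation and higher moments}

In this section constants depend only on $d$, and on $q$ where indicated.

\begin{proposition}\label{prop:mom}
Assume that $\beta\le2$, $Np^2\ge1$, $N$ is large in terms of $d$, and
\[
\tau_\beta\le g:=\delta_0+C_1N^{-1}\nn\cdot^{-a}.
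\]
Then $\|G_\beta(0,x)\|_q\le C_qh(x)$ for all $q\in\N$ and $x\in\Z^d$.
\end{proposition}

By \eqref{fkg}, weighting $\P$ with one factor $G(0,x)$ does no more than plant a random path in $\Gamma$. In $d>4$ a planted path has little effect on the next factor, except where it forms clumps. We show that clumps are rare and that rare clumps are harmless.

\begin{proof}
In this proof, distances and radii are measured in units of $L$. Balls are denoted by $\cB(u,r)$. Let $x\ne0$ and $\Lambda=\cB(0,(2N\nn x)^{2dq})$. Put $\tilde g=C_2(Np)^{-1}\nn\cdot^{-a}$, with $C_2$ fixed in Step~3.

We repeatedly use the \emph{longest link bound}. In a chain $u=w_0,\dots,w_{n+1}=v$, the longest link satisfies $g(w_{i+1}-w_i)\le(n+1)^ag(v-u)$, and likewise for $\tilde g$. Once that link is removed, the $n$ inner points can be summed one at a time.

\medskip\noindent\textit{Step 1: Atypical sets.}
Let $\ell_0=0$, $\ell_1=N$, $\ell_{j+1}=\ell_j^{30d}$ and $K=(30d)^2$. Given $U\subset\Lambda$, call $\cB(u,r)$ \emph{heavy} if it contains at least $N^{1/4}r^{5/2}$ points of $U$. For $j\ge0$, call $u\in\Z^d$ \emph{$(j+1)$-bad} if
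\begin{itemize}
\item $\cB(u,r)$ is heavy for some integer $r\in(\ell_j,\ell_{j+1}]$, or
\item $j\ge1$ and $\cB(u,\ell_{j+1})$ contains $K$ $j$-bad points at mutual distances greater than $5\ell_j$.
\end{itemize}
The \emph{rank} of $u\in U$ is the supremum of the $j$ for which $u$ is $j$-bad, and $0$ if there is none. Call $U$ \emph{$m$-typical} if all its points have rank at most $m$.

Let $\cV_{j+1}(u)$ consist of the functions $r^{-9/4}\one_{\cB(u,r)}$ with integer $r\in(\ell_j,\ell_{j+1}]$ and, if $j\ge1$, of all sums $V_1+\dots+V_K$ with $V_i\in\cV_j(u_i)$. Here the $u_i\in\cB(u,\ell_{j+1})$ have mutual distances greater than $5\ell_j$. Induction on $j$ gives:
\begin{enumerate}
\item[(i)] if $u$ is $j$-bad, then $\sum_{w\in U}V(w)\ge N^{1/4}K^{j-1}$ for some $V\in\cV_j(u)$;
\item[(ii)] each $V\in\cV_j(u)$ is supported in $\cB(u,2\ell_j)$ and has sum at most $CN\ell_j^{d-9/4}$;
\item[(iii)] $\sup(g*V)\le C$;
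\item[(iv)] $\log|\cV_j(u)|\le CK^{j-1}\log N$.
\end{enumerate}
For (iii), single balls satisfy $g*\one_{\cB(u,r)}\le Cr^{d-a}$. In a sum $V_1+\dots+V_K$, any point is within $\ell_j/2$ of at most one support. The other summands contribute at most $C\ell_j^{d-9/4-a}=C\ell_j^{-1/5}$, which is summable in $j$. For (iv), use $|\cV_{j+1}|\le(\ell_{j+1}^{d+2}|\cV_j|)^K$ and $K>30d$.

By (iii) and the longest link bound, there is a constant $\eta>0$ such that all these $V$ satisfy $\eta V\le1$ and
\begin{equation}\label{born}
\sum_{n\ge0}\tau(\eta V\tau)^n\le2g.
\end{equation}
Put $\Pi_V(U)=\prod_{w\in U}(1+\eta V(w))$, and $c_V=\exp(-\eta N^{1/4}K^{j-1}/2)$ for $V\in\cV_j(u)$. By (i) and (iv),
\begin{equation}\label{atyp}
\one\{U\text{ is not $m$-typical}\}\le\sum_Vc_V\Pi_V(U),\qquad\sum_Vc_V\le|\Lambda|e^{-K^mN^{1/5}}.
\end{equation}
The sums run over $j>m$, $u\in\Lambda$ and $V\in\cV_j(u)$.

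\medskip\noindent\textit{Step 2: Chains through a typical set.}
Let $U\ni0,x$ be $m$-typical. We split $U$ into \emph{blocks}. Each point of rank $0$ is a block. For $j\ge1$, link two points of rank $j$ if their distance is at most $t_j=\ell_{j+1}^{1/2}$, and take the connected components.

A point $u$ of rank $j\ge1$ is not $(j+1)$-bad. So the points of rank $j$ in $\cB(u,\ell_{j+1})$ are covered by fewer than $K$ balls of radius $5\ell_j$. Hence its block has diameter at most $2Kt_j$ and at most $\ell_j^{d+2}$ points. Also, no ball of integer radius $r>\ell_j$ around a point of rank $j\ge0$ is heavy. Since $Np\ge N^{1/2}$ and $a-5/2>2/5$, a dyadic decomposition gives
\begin{equation}\label{kato}
\sum_{\substack{w\in U\text{ of rank }j\\ |w-z|\ge Lt}}\tilde g(w-z)\le CN^{-1/4}\max(1,t)^{-2/5}\qquad(z\in\Z^d,\ t\ge\ell_j).
\end{equation}
Define
\[
Q_j(u,v)=\sum_{n\ge0}\;\sum_{D_1,\dots,D_n}\;\sum_{x_i,y_i\in D_i}\tilde g(x_1-u)\,\tilde g(x_2-y_1)\cdots\tilde g(v-y_n),
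\]
where $D_1,\dots,D_n$ are distinct blocks of rank at most $j$. The term $n=0$ is $\tilde g(v-u)$. By \eqref{kato} and the longest link bound, $Q_0(u,v)\le2\tilde g(v-u)$.

We show by induction that $Q_j(u,v)\le\ell_{j+1}^{2d}\,\tilde g(v-u)$. Cut each chain at its blocks of rank $j$, say $n$ of them, and apply the bound for $Q_{j-1}$ to the $n+1$ pieces. Then move $x_i,y_i$ to a fixed representative of their block. This costs a factor $C\ell_j^{2d+4}$ per block, because distinct blocks of rank $j$ are more than $t_j$ apart. It costs a further $(Ct_j)^{2a}\le\ell_{j+1}^d$ for the two end links. After the longest link is removed, \eqref{kato} bounds the sum over an end link by $2$, and over any other link by $t_j^{-2/5}=\ell_j^{-6d}$. Therefore
\[
\frac{Q_j(u,v)}{\tilde g(v-u)}\le4\,\ell_j^{2d}\ell_{j+1}^d\sum_{n\ge0}(n+1)^d\,\ell_j^{(4d+5)n-6d(n-2)_+}\le C\ell_j^{10d+10}\ell_{j+1}^d\le\ell_{j+1}^{2d}.
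\]

Put $A_0=2$ and $A_m=\ell_{m+1}^{4d}$ for $m\ge1$, and write $D(u)$ for the block of $u$. The bounds on sizes and diameters now give
\begin{equation}\label{chain}
\sum_{u\in D(0),\,v\in D(x)}Q_m(u,v)\le A_m\tilde g(x).
\end{equation}
They also give $1\le A_m\tilde g(x)$ if $D(0)=D(x)$.

\medskip\noindent\textit{Step 3: Planting.}
Let $\Gamma^U$ consist of the edges of $\Gamma$ inside $\Lambda$ and all edges of length at most $L$ with both ends in $U$. For $m$-typical $U\ni0,x$ we construct weights $X_i$, on edge sets with vertex sets $U_i$, such that
\begin{equation}\label{plant}
G_{\Gamma^U}(0,x)\le\sum_iX_i,\qquad\sum_i\E X_i\cdot\Pi_V(U_i\setminus U)\le A_m\tilde g(x)
\end{equation}
for all $V$ from Step~1 and for $V=0$.

Consider a term $X\,G_{\Gamma^U\setminus R}(u,x)$, where $u\in U$ and $X$ is a weight on a subset of $R$. We start from $X=1$, $R=\emptyset$, $u=0$. If $u\in D(x)$, bound the correlation by $1$ and stop. Otherwise apply Lemma~\ref{lem:back}(d) to $D(u)$, and let $R'$ be $R$ together with all edges touching $D(u)$. Expand the correlation of $y'$ and $x$ by (B1), and cut the path at its first visit $u'$ to $U$. The initial piece $\gamma$ uses no edge inside $U$. By (B2) and (B3), our term is at most the sum over $y\in D(u)$, $y'\notin D(u)$ and $\gamma$ of
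\[
X\,\theta\,\one\{yy'\in\Gamma^U\setminus R\}\,\rho_{\Gamma\setminus R'}(\gamma)\cdot G_{\Gamma^U\setminus(R'\cup\bar\gamma)}(u',x).
\]
These terms have the same form as before. The point $u'$ lies in a new block, since the blocks used so far have been isolated.

Fix $y$ and $u'$, and sum the expectations of the new weights, multiplied by $\Pi_V$ of the new vertices outside $U$. If $y'\notin U$, the edge $yy'$ contributes a factor $p$ by \eqref{fkg}. By Lemma~\ref{lem:weight} and \eqref{born}, the sum is at most
\[
\E X\,\big(\theta\,\one\{|u'-y|\le L\}+2\beta\,(J*g)(u'-y)\big)\le\E X\cdot\tilde g(u'-y)
\]
for a suitable $C_2$. Iterating and using \eqref{chain} proves \eqref{plant}.

\medskip\noindent\textit{Step 4: Conclusion.}
Let $M_q(U)=\E G_{\Gamma^U}(0,x)^q$. We claim that for all $U\subset\Lambda$ containing $0$ and $x$,
\[
M_q(U)\le(A_m\tilde g(x))^q+q\sum_Vc_V\Pi_V(U).
\]
Since $M_q\le1$, we may assume that $A_m\tilde g(x)\le1$ and, by \eqref{atyp}, that $U$ is $m$-typical. Then \eqref{fkg} gives $M_q(U)\le\sum_i\E X_i\cdot M_{q-1}(U\cup U_i)$. The claim follows from \eqref{plant} by induction on the power, with $\Lambda$ kept fixed.

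Take $U=\{0,x\}$. By Lemma~\ref{lem:weight}, the paths leaving $\Lambda$ contribute at most $\sum_{w\notin\Lambda}g(w)g(x-w)\le C(N\nn x)^{-dq}$ to $\E G(0,x)$. As $G\le1$,
\[
\E G(0,x)^q\le(A_m\tilde g(x))^q+4q|\Lambda|e^{-K^mN^{1/5}}+C_q(N\nn x)^{-dq}.
\]
Choose the least $m\ge0$ with $K^mN^{1/5}\ge C'_q\log(N\nn x)$, where $C_q'$ is so large that the second term is at most the third.

It remains to check that $A_m\le C_q\nn x^{1/20}$. This is clear for $m=0$. For $m\ge1$, minimality gives
\[
\log A_m=4d\,(30d)^m\log N\le C_q(30d)^{-m}N^{-1/5}\log N\cdot\log(N\nn x).
\]
If $N$ is large in terms of $q$, then $m\ge1$ forces $\nn x\ge N$, and the bound follows. For each of the finitely many other $N$ it follows because $m\to\infty$ as $|x|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mom}]
We verify the assumptions of Theorem~\ref{thm:box} and show that $\mathcal E<\delta$ on $[0,\beta_c)$.

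\medskip\noindent\textit{Step 1: The upper inequality.}
Let $\theta'$ correspond to $\beta'\in(0,\beta)$. In (B1) at $\beta$ write
\[
\theta^n=\theta'^{\,n}+\sum_{i=1}^n\theta'^{\,i-1}(\theta-\theta')\theta^{n-i}.
\]
By (B2) and (B3), with $\rho'$ taken at $\beta'$,
\[
G_\beta(0,z)\le G_{\beta'}(0,z)+\frac{\theta-\theta'}{\theta'}\sum_{w,w'}\;\sum_{\gamma:0\to(w,w')}\rho'_\Gamma(\gamma)\,G_{\beta,\Gamma\setminus\bar\gamma}(w',z).
\]
Now \eqref{fkg}, \eqref{prefix} and $Np(\theta-\theta')\le\beta-\beta'$ give \eqref{I1} for all $\beta'\le\beta$. The case $\beta'=0$ follows by continuity in finite volume. Iterating \eqref{I1} shows that $\chi(\beta)<\infty$ if $(\beta-\beta')\chi(\beta')<1$. Hence $\beta_c\ge1$ and $\chi(\beta')\ge1/(\beta_c-\beta')$.

Cutting paths at their exit from $\Lambda_r$ gives in the same way
\[
\tau(z)\le\beta\sum_{w\in\Lambda_r,\,w'\notin\Lambda_r}\tau(w)J(w'-w)\tau(z-w')\qquad(z\notin\Lambda_r).
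\]
If $\chi(\beta)<\infty$, the coefficients sum to less than $1$ for large $r$, so $\tau_\beta$ decays exponentially.

By the random-cluster representation, restricting the graph to $\Lambda_r$ changes $\langle\prod_{v\in A}\sigma_v\rangle$ by at most $\sum_{v\in A}\sum_{w\notin\Lambda_r}G(v,w)$. So finite-volume correlations converge in $L^1$, locally uniformly in $\beta<\beta_c$. By the Lebowitz inequality, the finite-volume derivatives of $\tau_\beta(z)$ converge locally uniformly too. Thus $\tau_\beta(z)$ is continuously differentiable, and
\begin{equation}\label{der}
\partial_\beta\tau_\beta(z)=\frac1{Np}\sum_{\{x,y\}}\E\big[\one\{xy\in\Gamma\}\,T_{xy}(0,z)\big].
\end{equation}
It is left-continuous everywhere, being an increasing limit of continuous increasing functions.

\medskip\noindent\textit{Step 2: The lower inequality.}
Adding the edge $xy$ multiplies $T_{xy}(0,z)\ge0$ by $(1-\theta^2)/(1+\theta\langle\sigma_x\sigma_y\rangle)^2\ge1-2\theta$. So we obtain a lower bound if the indicator in \eqref{der} is replaced by $(1-2\theta)p$. By \eqref{tree} and the FKG inequality,
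\begin{multline*}
\partial_\beta\tau(z)\ge(1-2\theta)(\tau*J*\tau)(z)\\-\sum_{u,x,y}J(x-y)\,\E[G(0,u)G(z,u)G(u,x)G(u,y)].
\end{multline*}

Call a two-point function on $\Gamma$ with at most two added edges a \emph{line}. For a product $F$ of lines, telescoping and Lemma~\ref{lem:back}(b) provide a function $F_{ww'}$ as in Lemma~\ref{lem:amp}. In each of its terms, one line from $s$ to $t$ is replaced by $\theta$ times two lines, from $s$ to $w$ and from $w'$ to $t$, or the same with $w,w'$ exchanged. The edge $ww'$ is added in some of the other lines. We can order the telescoping so that it is never added in one chosen line.

Apply Lemma~\ref{lem:amp} to the factor $G(0,u)$, choosing the line at $z$. Every resulting term has exactly one line at $z$. Apply Lemma~\ref{lem:amp} to that line. This yields \eqref{I2} with $H_\beta=2\theta J+\tilde H_\beta$. Here $\tilde H_\beta(v)$ is a sum of expectations of products of at most six lines, which together with the factors $J$ form a connected diagram containing $0$ and $v$.

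The function $H_\beta$ is even and $H_0=0$. It decays exponentially, because a line from $s$ to $t$ has sixth moment at most $p^{-2}\tau(t-s)$. It is continuous in $\beta$ by Step~1 and dominated convergence.

\medskip\noindent\textit{Step 3: Closing the bounds.}
Suppose $\mathcal E(\beta)<\delta$. Then \eqref{decay} holds and Proposition~\ref{prop:mom} applies. Interpolating between $L^1$ and $L^{2q}$,
\begin{equation}\label{line}
\|G(s,t)\|_q\le C_qh(t-s)e^{-c_q|t-s|/\xi}.
\end{equation}
If $|w-w'|\le L$, one of $\nn{s-w}$ and $\nn{w'-t}$ is at least $\nn{s-t}/3$. Hence
\begin{equation}\label{3g}
\theta\,h(s-w)h(w'-t)\le Ch(s-t)\big(h(s-w)+h(w'-t)\big).
\end{equation}
By Lemma~\ref{lem:back}(b) and $\xi\ge cL$, every line therefore satisfies \eqref{line}. Also $\sum h^2\le C$ and $(h*J*h)(0)\le C/(Np^2)$, because $2\alpha>d$ and $J(0)=0$.

Apply H\"older's inequality to each diagram. As the diagram is connected, the exponential factors absorb the weight $1+|v|_2^2/\xi^2$. Fix $u$ and sum over the other vertices. Each use of Lemma~\ref{lem:amp} created at most one pair $w,w'$, split one line, and added a line from $w'$ to an old vertex. By \eqref{3g} and $\sum h^2\le C$, summing over the newest pair restores the unsplit line, up to a constant. The same holds for the older pair, unless the line at $z$ was split. In that case the pair is joined to $u$ by two lines, and the sum is at most $\sum h^2$.

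What remains is $(h*J*h)(0)$. The same bounds hold at all smaller $\beta$, so $\mathcal E(\beta)\le C/(Np^2)\le\delta/2$ if $C_0$ is large. By continuity, $\mathcal E<\delta$ on $[0,\beta_c)$. This proves everything except the second bound in \eqref{mom}. The case $\beta=\beta_c$ follows by monotone convergence.

\medskip\noindent\textit{Step 4: Sums of correlations.}
We may assume that $f$ has finite support and $q\ge2$. Let $\mu_q=\sup_x\|Gf(x)\|_q<\infty$. Use Lemma~\ref{lem:amp} with $v=x$, $F=Gf(x)^{q-1}$ and
\[
F_{ww'}=q\theta\big(G(x,w)Gf(w')+G(x,w')Gf(w)\big)\big(Gf(x)+Gf(w)+Gf(w')\big)^{q-2}.
\]
Sum against $f(z)$, and use H\"older's inequality with exponents $2q$, $2q$ and $q/(q-1)$. Since $\sum h^2\le C$, we get $\mu_q^q\le C_q\,\mu_1\mu_q^{q-1}$. Finally, $\mu_1=\sup(\tau*f)$.
\end{proof}

\section{Homogenization}

From now on constants may depend on $L$ and $p$. We identify a random variable $Y$ with the stationary field $Y(x)$ obtained by shifting $\Gamma$. We put $\nabla_eY=Y(\Gamma\cup e)-Y(\Gamma\setminus e)$. Let $I$ be the event that $0$ lies in an infinite component of $\Gamma$. Almost surely there is at most one such component \cite{BK}.

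The next proposition says that the far end of a long correlation forgets the graph near its starting point.

\begin{proposition}\label{prop:hom}
Let $\beta_n\uparrow\beta_c$, $k_n\to0$ and $e_n(z)=e^{ik_n\cdot z}-\pi_{\beta_n}(k_n)$. For every $y$ and every finite $D$,
\[
\chi(\beta_n)^{-1}G^D_{\beta_n}e_n(y)\to0\quad\text{in }L^2 .
\]
Moreover, Theorem~\ref{thm:two}(b) holds.
\end{proposition}

\begin{proof}
Write $G_n=G_{\beta_n}$, $\chi_n=\chi(\beta_n)$ and $G=G_{\beta_c}$. By \eqref{mom}, convergence in $L^1$ suffices. Since $e_n(z)-e_n(z-y)\to0$ uniformly in $z$, we may take $y=0$. We may also pass to subsequences.

\medskip\noindent\textit{Step 1: Compactness.}
Let $\varphi_j(v)=c_je^{-|v|_1/j}$, with $c_j$ chosen so that $\sum_v\varphi_j(v)\tau_{\beta_c}(v)=1$. Then $c_j\downarrow0$, because $\chi(\beta_c)=\infty$. Both $\varphi_j$ and $\tau_{\beta_c}$ are positive definite, so $\tau_{\beta_c}*\varphi_j\le1$. The Fourier transform of $e^{-|v|_1/(2j)}$ is at most $2^d$ times that of $e^{-|v|_1/j}$. Hence $c_j\le2^dc_{2j}$, and so
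\begin{equation}\label{doub}
\varphi_j(u)\varphi_j(v)\le4^d\varphi_{2j}(u)\varphi_{2j}(v-u).
\end{equation}
Define
\[
P_jY=\sum_vG(0,v)\varphi_j(v)Y(v),\qquad\psi_j=P_j1.
\]
By translation invariance, $\E[Y'P_jY]=\E[YP_jY']$. We have $\E\psi_j=1$, and $\|\psi_j\|_q\le C_q$ by \eqref{mom}. So $P_j$ is bounded from $L^\infty$ to $L^4$, uniformly in $j$. By symmetry it is bounded from $L^{4/3}$ to $L^1$, and by interpolation from $L^4$ to $L^2$.

Put $S_n=G_n1(0)/\chi_n$ and $\Xi_n=G_ne_n(0)/\chi_n$. Then $\E S_n=1$, $\E\Xi_n=0$ and $|\Xi_n|\le2S_n$. If $Y$ is any of $\psi_j$, $S_n$, $\Xi_n$, then Lemma~\ref{lem:back}(b) and \eqref{mom} give $\|\nabla_{ww'}Y\|_2\le Ch(w)$. Since $\sum h^2<\infty$, the Efron--Stein inequality shows that these variables are uniformly approximated in $L^2$ by functions of finitely many edges. They therefore form a precompact set.

We fix a subsequence of indices $j$ along which $\psi_j\to\psi$, once and for all. We may assume $S_n\to S$ and $\Xi_n\to\Xi$. These limits hold in every $L^q$, $q<\infty$. All three vanish outside $I$, because $c_j\to0$ and $\chi_n\to\infty$. For every $u$ we also have $G_ne_n(u)/\chi_n\to\Xi(u)$.

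\medskip\noindent\textit{Step 2: Irreducibility.}
We claim that for events $A,A'\subset I$ of positive probability,
\begin{equation}\label{irr}
\liminf_j\E[\one_AP_j\one_{A'}]>0.
\end{equation}
Let $A_r$ be the event that $\one_A(u)=1$ for some $u$ within $\Gamma$-distance $r$ of $0$. By ergodicity and uniqueness of the infinite component, $A_r\uparrow I$ almost surely, and likewise $A'_r\uparrow I$. So for some $r$ and all large $j$,
\[
\E[\one_{A_r}P_j\one_{A'_r}]\ge1-\E[\psi_j(1-\one_{A_r})]-\E[\psi_j(1-\one_{A'_r})]\ge\tfrac12.
\]
If $u$ and $u'$ are within $\Gamma$-distance $r$ of $0$ and $v$, then $G(0,v)\le\theta^{-2r}G(u,u')$ by Griffiths' inequality. Also $\varphi_j(v)\le2\varphi_j(u'-u)$ for large $j$. By translation invariance, the left-hand side is thus at most $C_r\E[\one_AP_j\one_{A'}]$. This proves \eqref{irr}. In particular, $\psi>0$ almost surely on $I$.

\medskip\noindent\textit{Step 3: A count with small variance.}
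For $t\in(0,1)$ and $j_1<\dots<j_M$ put
\[
\zeta=\frac1{\max(\psi,t)},\qquad\omega(v)=\frac{\zeta(v)}M\sum_{i=1}^M\varphi_{j_i}(v).
\]
Let $W_n$ be the matrix of Lemma~\ref{lem:cur}(a) at $\beta_n$. Then
\begin{equation}\label{var}
\lim_n\chi_n^{-1}\E W_n1(0)=1-2\,\E[G\omega S(0)]+2\,\E[G\omega G\omega S(0)].
\end{equation}
Let $j_M\to\infty$, then $j_{M-1}\to\infty$, and so on, ending with $j_1$. Put $b=\E[\psi\zeta S]$. Since $\E P_j(\zeta S)=\E[\psi_j\zeta S]$, the first expectation on the right tends to $b$. The second is the average of the $M^2$ numbers
\[
B(j,j')=\sum_{u,v}\varphi_j(u)\varphi_{j'}(v)\,\E[G(0,u)\zeta(u)G(u,v)\zeta(v)S(v)],
\]
with $j,j'\in\{j_1,\dots,j_M\}$. There are three cases.
\begin{itemize}
\item If $j>j'$, H\"older's inequality gives $B(j,j')\le Ct^{-2}c_j\sum_v\varphi_{j'}(v)$. This tends to $0$ as $j\to\infty$.
\item If $j=j'$, then \eqref{doub} gives $B(j,j)\le4^dt^{-2}\E[\psi_{2j}P_{2j}S]\le Ct^{-2}$.
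\item If $j<j'$, use $\varphi_{j'}(v)\le e^{|u|_1/j'}\varphi_{j'}(v-u)$ and $\psi\zeta\le1$. As $j'\to\infty$,
\[
B(j,j')\le\E[\psi_j\zeta P_{j'}(\zeta S)]+o(1)\le b+Ct^{-2}\|\psi_j-\psi\|_2+o(1).
\]
\end{itemize}
So the iterated upper limit of \eqref{var} is at most $1-b+C/(t^2M)$. By Step~2, $b\to\E S=1$ as $t\to0$.

Now let $\eps>0$. Choose $t\le\eps$ small, and then $M$ large. By Lemma~\ref{lem:cur}(a) and the Cauchy--Schwarz inequality, there are arbitrarily large $j_1<\dots<j_M$ such that for all finite $D$
\begin{equation}\label{ope}
\limsup_n\chi_n^{-1}\E\sum_z\big|(G_n^D-G_n^D\omega G_n^D)(0,z)\big|\le C_D\,\eps .
\end{equation}

\medskip\noindent\textit{Step 4: $\Xi=0$ and $S=\psi$.}
Let $Y$ be one of $\operatorname{Re}\Xi$, $\operatorname{Im}\Xi$ and $S-\psi$. Then $\E Y=0$, $Y$ vanishes outside $I$, and for large $j_1$
\begin{equation}\label{inv}
\Big\|Y-\frac1M\sum_iP_{j_i}(\zeta Y)\Big\|_1\le C\eps .
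\end{equation}
For $\Xi$ and $S$ this is \eqref{ope} with $D=\emptyset$. For $\psi$ use
\[
\|\psi-P_j(\zeta\psi)\|_1\le\|\psi-\psi_j\|_1+\E[\psi_j(1-\zeta\psi)]\le t+o(1).
\]
Suppose that $Y\ne0$. For some $s\in(0,1)$, both $A=\{Y>0\}$ and $A'=\{Y<-s,\ \psi<1/s\}$ have positive probability. On $A'$ we have $\zeta|Y|\ge s^2$, so
\[
\E[\operatorname{sgn}(Y)P_j(\zeta Y)]\le\E[\psi_j\zeta|Y|]-s^2\,\E[\one_AP_j\one_{A'}].
\]
By \eqref{irr}, the right-hand side is at most $\E|Y|-c$ for large $j$, with $c>0$ independent of $\eps$ and $t$. For small $\eps$ this contradicts \eqref{inv}. Hence $\Xi=0$ and $S=\psi$. Since $\psi$ does not depend on $(\beta_n)$, Theorem~\ref{thm:two}(b) follows.

\medskip\noindent\textit{Step 5: General $D$.}
By \eqref{ope}, $G_n^De_n(0)$ differs from $G_n^D\omega G_n^De_n(0)$ by at most $(2C_D\eps+o(1))\chi_n$ in $L^1$. Replace the last $G_n^D$ by $G_n$. By Lemma~\ref{lem:back}(c) and \eqref{mom}, this costs at most
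\[
2\sum_u\sum_{v\in D}\E[G(0,u)\omega(u)G(u,v)G_n1(v)]\le C|D|t^{-1}c_{j_1}\chi_n,
\]
which is below $\eps\chi_n$ for large $j_1$. Finally, $\chi_n^{-1}G_n^D\omega G_ne_n(0)\to0$ in $L^1$, because $\Xi=0$ and $\omega$ is bounded by a summable deterministic function. Let $\eps\to0$.
\end{proof}

\begin{corollary}\label{cor:ode}
As $\beta\uparrow\beta_c$ and $k\to0$ jointly,
\[
\frac{d\,\pi_\beta(k)}{d\log\chi(\beta)}=\pi_\beta(k)^2-\pi_\beta(k)+o(1).
\]
\end{corollary}

\begin{proof}
Let $\pi=\pi_\beta(k)$ and $e(z)=e^{ik\cdot z}-\pi$. By \eqref{der} and translation invariance, $\partial_\beta\hat\tau_\beta(k)-\pi^2\partial_\beta\chi$ equals
\[
\frac1{2Np}\sum_{0<|y|\le L}\E\Big[\one\{0y\in\Gamma\}\sum_{s,z}\big(e^{-ik\cdot s}e(z)+\pi\,\overline{e(s)}\big)T_{0y}(s,z)\Big].
\]
Since $T_{0y}$ is symmetric, Lemma~\ref{lem:cur}(b) applies to both parts. By Proposition~\ref{prop:hom} and \eqref{mom}, the modulus of this expression is at most $o(\chi^2)+C\chi^2\sum_{u\notin\Lambda_r}h(u)^2$ for every $r$. So it is $o(\chi^2)$. Now differentiate $\hat\tau_\beta/\chi$ and use \eqref{chi}.
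\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:two}}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Part (b) was proved above, so we turn to (a).

\medskip\noindent\textit{Step 1: Fourth moments.}
Let $\nu_\beta=J*\tau_\beta/\chi(\beta)$ and $m_4(\beta)=\sum_x|x|_2^4\,\nu_\beta(x)$. If $\chi(\beta)=2\chi(\beta')$, then $z:=(\beta-\beta')\chi(\beta')\le0.51$ by \eqref{chi}. Iterating \eqref{I1} gives
\[
\nu_\beta\le\frac12\sum_{n\ge1}z^{n-1}\nu_{\beta'}^{*n}.
\]
The fourth moment of $\nu_{\beta'}^{*n}$ is at most $n\,m_4(\beta')+Cn^2\xi(\beta')^4$. Hence $m_4(\beta)\le2.1\,m_4(\beta')+C\xi(\beta')^4$, whereas $\xi(\beta)^4\ge3.8\,\xi(\beta')^4$ by \eqref{chi}. So $m_4/\xi^4$ is bounded, and uniformly in $\beta<\beta_c$ and $k$,
\begin{equation}\label{taylor}
\hat J(k)\pi_\beta(k)=1-\xi(\beta)^2|k|_2^2+O(\xi(\beta)^4|k|_2^4).
\end{equation}

\medskip\noindent\textit{Step 2: Identification of the limit.}
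Let $\beta_n\uparrow\beta_c$ and $\xi_n=\xi(\beta_n)$. By tightness we may assume that $\pi_{\beta_n}(\kappa/\xi_n)\to u(\kappa)$ locally uniformly. By \eqref{taylor}, $u(\kappa)=1-|\kappa|_2^2+O(|\kappa|_2^4)$.

Fix $\lambda\ge1$ and define $\beta_n'$ by $\chi(\beta_n)=\lambda\chi(\beta'_n)$. Integrating the equation of Corollary~\ref{cor:ode} gives
\[
\pi_{\beta'_n}(\kappa/\xi_n)\to u_\lambda(\kappa):=\frac{\lambda u(\kappa)}{1+(\lambda-1)u(\kappa)}.
\]
As $\kappa\to0$ we have $1-u_\lambda(\kappa)\sim|\kappa|_2^2/\lambda$. Comparison with \eqref{taylor} at $\beta_n'$ shows that $\xi(\beta'_n)^2/\xi_n^2\to1/\lambda$. As $\xi$ is monotone, this is the asserted regular variation. The statement on $\xi(\beta)$ follows, since $(\beta_c-\beta)\chi(\beta)\in[1,2]$ by \eqref{chi}.

Using \eqref{taylor} at $\beta_n'$ once more, we get for every $\kappa$
\[
\lambda(1-u_\lambda(\kappa))=|\kappa|_2^2+O(|\kappa|_2^4/\lambda).
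\]
Letting $\lambda\to\infty$ yields $u(\kappa)>0$ and $(1-u(\kappa))/u(\kappa)=|\kappa|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As in \cite{KLS1}, we first compute an average over the graph and then show that it is typical.

\medskip\noindent\textit{Step 1: The averaged covariance.}
We show that the measures
\[
s_n^{-1}\sum_x\tau_{\beta_n}(x)\,\delta_{x/n}
\]
converge vaguely to the Green function of $m^2-\Delta$. Then $\E\langle\Phi_n(f_i)\Phi_n(f_j)\rangle_{\beta_n}$ converges to the stated covariance. For $m>0$, Theorem~\ref{thm:two}(a) gives $\chi(\beta_n)/s_n\to m^{-2}$, and the Fourier transforms converge to $(m^2+|\kappa|_2^2)^{-1}$, as required.

For $m=0$ we need to control the last part of the approach to $\beta_c$. Given a compact set, choose $\varphi\ge0$ that is at least $1$ on it and has a bounded, nonnegative, compactly supported Fourier transform. A multiple of a dilated Fej\'er kernel will do. Then $\varphi(x/n)=\int e^{ik\cdot x}\varrho_n(dk)$, where $\varrho_n\ge0$ has mass $\varphi(0)$, density at most $Cn^d$ and support in $\{|k|\le C/n\}$. Put
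\[
F_j(\beta)=\sum_x\tau_\beta^{*j}(x)\varphi(x/n)=\int\hat\tau_\beta^{\,j}\,d\varrho_n .
\]
By \eqref{I1} and $\hat J\le1$, we have $\partial_\beta F_j\le jF_{j+1}$.

For small $k$ we have $\pi_\beta(k)\le1/5$ whenever $\xi(\beta)|k|_2\ge3$. Indeed, $\pi_\beta(k)$ is close to $1/10$ when $\xi(\beta)|k|_2=3$, and by Corollary~\ref{cor:ode} it cannot cross $1/5$ upwards. Therefore
\[
F_3\le\tfrac15\chi F_2+C\chi^3(n/\xi)^d.
\]
For $\chi\ge s_n$, \eqref{chi} and $d\ge5$ give $(n/\xi)^d\le(s_n/\chi)^2$, and hence
\[
\frac{dF_2}{d\log\chi}\le\tfrac12F_2+Cs_n^2 .
\]
Since $F_2\le Cs_n^2$ when $\chi=s_n$, it follows that $F_2\le Cs_n^{3/2}\chi^{1/2}$. Integrating $\partial_\beta F_1\le F_2$ with the help of \eqref{chi}, we obtain
\[
s_n^{-1}\big(F_1(\beta_c)-F_1(\beta)\big)\le C\,(s_n/\chi(\beta))^{1/2}\qquad\text{if }\xi(\beta)\ge n.
\]
Take $\xi(\beta)=n/m'$ with $m'\in(0,1)$. Then $\beta\le\beta_n$ for large $n$. So on our compact set, the measures at $\beta_n$ and at $\beta$ differ by a mass of at most $Cm'+o(1)$. Letting $m'\downarrow0$ settles the case $m=0$.

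\medskip\noindent\textit{Step 2: Self-averaging.}
By splitting into positive and negative parts, we may assume that all $f_i\ge0$. Let them be supported in $[-R,R]^d$, and put $X_n(u)=\sum_{|x|\le Rn}G_{\beta_c}(u,x)$. By \eqref{mom}, $4\alpha>d$ and $s_n=n^{2+o(1)}$,
\begin{equation}\label{small}
\frac1{(n^ds_n)^2}\sum_u\|X_n(u)\|_q^4\le C_q\,\frac{n^{d+4(d-\alpha)}}{n^{2d+4+o(1)}}\le C_q\,n^{-1/2}.
\end{equation}
Let $Y_n=\langle\Phi_n(f_i)\Phi_n(f_j)\rangle_{\beta_n}$. By Lemma~\ref{lem:back}(b),
\[
|\nabla_{ww'}Y_n|\le C\,\frac{X_n(w)X_n(w')}{n^ds_n}.
\]
Burkholder's inequality and \eqref{small} give
\[
\|Y_n-\E Y_n\|_8^2\le C\sum_e\|\nabla_eY_n\|_8^2\le Cn^{-1/2}.
\]
By the Borel--Cantelli lemma, $Y_n-\E Y_n\to0$ almost surely. In the same way, \eqref{small} shows that $Z_n:=(n^ds_n)^{-2}\sum_uX_n(u)^4\to0$ almost surely.

\medskip\noindent\textit{Step 3: Gaussianity.}
Fix a graph for which these limits hold, and let $f=\sum_it_if_i$ with all $t_i\ge0$. Let $u_2$ and $u_4$ be the second and fourth cumulants of $\Phi_n(f)$. Newman's inequality \cite{N}, a consequence of the Lee--Yang theorem, states that
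\[
\frac{u_2}2+\frac{u_4}{24}\le\log\big\langle e^{\Phi_n(f)}\big\rangle_{\beta_n}\le\frac{u_2}2 .
\]
By \eqref{tree}, $|u_4|\le CZ_n\to0$. By Steps~1 and~2, $u_2\to\int f(m^2-\Delta)^{-1}f$. The laws of $(\Phi_n(f_i))_{i\le r}$ are thus tight, and their Laplace transforms converge on $[0,\infty)^r$ to that of the stated Gaussian law. This determines every subsequential limit.
\end{proof}

\begin{remark}
We have shown that $s_n/n^2$ is slowly varying. We expect it to converge, but we do not prove this. It would follow from a sufficiently strong rate in Corollary~\ref{cor:ode}. We also make no claim for $\beta>\beta_c$ or for the nearest-neighbour model. Assumption \eqref{ass} enters only through Theorem~\ref{thm:mom}.
\end{remark}

\end{document}
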